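# Arthur's Multiplicity Formula for the Unipotent Parameters of $F_4$

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove Arthur's multiplicity formula for the four unipotent parameters of the split group $F_4$ over an arbitrary number field. The result covers every member of the global packets that is spherical at the Archimedean places, and it counts cuspidal and residual realizations together. For the orbit $F_4(a_3)$ the multiplicities are dimensions of spaces of $S_4$-invariants. The proof compares $F_4$ with twisted $E_6$, where this parameter is no longer discrete.

**Key words:** Automorphic forms, Arthur packets, Eisenstein series, trace formula.

# 1. Introduction

A unipotent Arthur parameter raises two questions:

- Which members of its packet occur in the discrete spectrum?
- How many times does each of them occur?

Halawi [Ha] determined the members for $F_4$ that are leading terms of degenerate Eisenstein series. Eisenstein series on $F_4$ cannot answer either question in full, because they do not see cusp forms. We answer both by proving the multiplicity formula stated as a conjecture in the introduction of [Ha]. We keep the convention of that work that Archimedean components are spherical.

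## 1.1 General setting

Let $F$ be a number field and let $G$ be the split group of type $F_4$ over $F$. A unipotent parameter corresponds to a distinguished nilpotent element $e$ of the dual Lie algebra. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$, put $\lambda_e=h/2$, and let $A_e$ be the centralizer of the triple. For the orbits $F_4$, $F_4(a_1)$, $F_4(a_2)$, $F_4(a_3)$, the group $A_e$ is $1$, $S_2$, $S_2$, $S_4$ respectively.

Let $\nu$ be a finite place and let $\rho$ be an irreducible representation of $A_e$, other than the sign character of $S_4$. Kazhdan and Lusztig attach to $(e,\rho)$ an Iwahori-spherical discrete series $\delta_\nu(e,\rho)$. Its Aubert dual is denoted $\pi_\nu(e,\rho)$. At every place, $\pi_\nu(e,1)$ is the spherical representation with parameter $\lambda_e$. The member attached to the sign character is constructed in Theorem 1.1.

Let $\eta=(\rho_\nu)$ be a family of irreducible representations of $A_e$, trivial at the Archimedean places and at almost all places. Set
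$$\pi(\eta)=\otimes_\nu\pi_\nu(e,\rho_\nu),\qquad m(\eta)=\frac1{|A_e|}\sum_{s\in A_e}\prod_\nu\operatorname{tr}\rho_\nu(s).$$
We write $m_{disc}$, $m_{res}$ and $m_{cusp}$ for multiplicities in the discrete, residual and cuspidal spectra.

## 1.2 The goal

**Theorem 1.1.**

1. Let $e$ be of type $F_4(a_3)$ and let $\nu$ be finite. The Steinberg character of the endoscopic group of type $A_2\times A_2$ transfers to
$$\delta_\nu(e,1)-\delta_\nu(e,[2,2])+\pi_\nu(e,\mathrm{sgn}),$$
where $\pi_\nu(e,\mathrm{sgn})$ is an irreducible supercuspidal representation of $G(F_\nu)$.
2. For each of the four orbits and every $\eta$, one has $m_{disc}(\pi(\eta))=m(\eta)$.
3. Let $\pi$ be a discrete automorphic representation with $\pi_\nu=\pi_\nu(e,1)$ at the Archimedean places and at almost all places. If every finite component of $\pi$ is Iwahori-spherical, then $\pi=\pi(\eta)$ for some $\eta$.

We apply this to the representations $\pi^{\mathcal S,3}$ of [Ha]. Their local component $\pi^3_{2,\nu}$ turns out to correspond to the three-dimensional representation $[3,1]$ of $S_4$, and not to the two-dimensional one as was expected there.

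**Corollary 1.2.** If $n=|\mathcal S|\ge1$, then
$$m_{disc}(\pi^{\mathcal S,3})=\frac{3^n+6+9(-1)^n}{24},\qquad m_{res}(\pi^{\mathcal S,3})\le 19\cdot2^{n-1}.$$
In particular, $m_{cusp}(\pi^{\mathcal S,3})\sim3^n/24$ as $n\to\infty$.

We do not treat non-spherical Archimedean components, and part 3 does not cover general ramified components. We expect $\pi_\nu(e,\mathrm{sgn})$ to be the unipotent supercuspidal representation with this label in Lusztig's classification, but we do not prove it.

## 1.3 Main difficulties

The local problem is to decompose the packet according to the endoscopic groups. We solve it using Jacquet modules and the elliptic inner product.

There are two global problems.

- Pseudo-coefficients compute alternating sums of multiplicities. One must exclude the other constituents of the principal series with parameter $\lambda_e$.
- The stable term of the trace formula of $G$ must be evaluated.

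Both are solved on $E_6$. There $F_4(a_3)$ becomes the non-distinguished orbit $D_4(a_1)$. A cusp form with this parameter would give a triple pole of an Eisenstein series on $E_7$, and a geometric argument excludes residual forms. Only three terms of the twisted trace formula remain. They give a bound for the stable term, and integrality then determines it.

## 1.4 Relation to earlier work

The unipotent residual spectrum was studied by Mœglin [M91] for classical groups and by Kim [Ki] for $G_2$. Its everywhere spherical part is known for all split groups [DHO, KO]. For $G_2$, Gan, Gurevich and Jiang [GGJ] constructed the cuspidal members by a theta correspondence.

The comparison with a larger twisted group is Arthur's method [A13]. Takanashi [Ta] applies triality in this way to $G_2$. The geometric view of Eisenstein series in Section 4.3 is inspired by [KO].

We use the stable twisted trace formula [MW16] and the classification for classical groups [A13, AGIKMS]. These rest on the twisted weighted fundamental lemma, which is proved in the recent preprint [HD].

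## 1.5 The outline of the paper

- Section 2 fixes notation and states the results we quote.
- Section 3 contains the local arguments.
- Section 4 studies the discrete spectrum of the auxiliary groups.
- Section 5 proves Theorem 1.1 and Corollary 1.2.

# 2. Preliminaries

**Groups.** Groups are split and pinned unless stated otherwise. For a group $H$ we write $T$, $B$, $W$ and $\hat H$ for its torus, Borel subgroup, Weyl group and dual group. The standard maximal compact and Iwahori subgroups are $K_\nu$ and $J_\nu$. An element $\mu\in\hat{\mathfrak t}$ defines a character $|\cdot|^\mu$ and a principal series $i_T^H(\mu)$.

We define $\lambda_e$ as above for every nilpotent $e\in\hat{\mathfrak h}$. The $W$-orbit of $\lambda_e$ determines the orbit of $e$. The group $A_e=A_e^H$ is the centralizer of the triple modulo $Z(\hat H)$. We put $\pi_e^H=\otimes_\nu\pi_\nu(e,1)$.

**Iwahori-spherical representations.** An irreducible representation is *cotempered* if its Aubert dual is tempered. A Borel subalgebra of $\hat{\mathfrak h}$ containing $\lambda\in\hat{\mathfrak t}$ has a *type* in $W\lambda$, namely the image of $\lambda$ in the universal Cartan algebra.

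Let $Y_e$ be the variety of Borel subalgebras containing $e$ and $\lambda_e$. Let $Y_e(\mu)$ be its part of type $\mu$. We use the following facts for semisimple $H$ [KL, L89, L02].

- **(K1)** If $\lambda$ is real and $i_T^H(\lambda)$ has a tempered or cotempered subquotient, then $\lambda\in W\lambda_e$ for some $e$.
- **(K2)** Let $e$ be distinguished. The tempered subquotients of $i_T^H(\lambda_e)$ are the discrete series $\delta(e,\rho)$, where $\rho$ occurs in $H_*(Y_e)$. The exponent $\mu$ has multiplicity $\dim\operatorname{Hom}_{A_e}(\rho,H_*(Y_e(\mu)))$ in $\delta(e,\rho)$. There is no odd homology.
- **(K3)** The multisets of exponents of the $\delta(e,\rho)$ are linearly independent [EM].

**Endoscopic groups.** Split endoscopic data are taken with the obvious embedding, and transfer factors are normalized by the pinning.

Let $\mathcal F$ be the set of groups whose dual is a connected semisimple subgroup of $\hat G$ containing $\hat T$. The proper subgroups have types
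$$B_4,\quad D_4,\quad C_3A_1,\quad B_2A_1^2,\quad A_3A_1,\quad A_2^2,\quad A_1^4 .$$
Each of the first three has one non-regular distinguished orbit: $(5,3,1)$, $(5,3)$ and $(4,2)\times(2)$ respectively. The others have none. Comparing the lengths of the $\lambda_e$ gives:

- **(U)** If $H,H'\in\mathcal F$ and $\hat H'\subsetneq\hat H$, a distinguished orbit of $\hat H$ meets $\hat{\mathfrak h}'$ in at most one orbit, which is distinguished.

Let $H\in\mathcal F$, let $e$ be distinguished, and let $s\in A_e$. Denote by $H_s$ the endoscopic datum with dual group $Z_{\hat H}(s)^0$. By (U), the conjugacy classes of $A_e$ correspond in this way to the split elliptic data whose dual Lie algebra meets the orbit of $e$.

For these data, the local and global coefficients $\iota(H,H_s)$ both equal $|\mathrm{Out}|^{-1}|Z(\hat H_s)/Z(\hat H)|^{-1}$. Here $\mathrm{Out}$ is the outer automorphism group of the datum. By (U), $Z_{A_e}(s)$ surjects onto $\mathrm{Out}$. Hence
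$$\iota(H,H_s)\,|A_e^{H_s}|^{-1}=|Z_{A_e}(s)|^{-1}.\tag{2.1}$$

Let $E$ be the adjoint group of type $E_6$, let $\vartheta$ be its pinned involution, and put $\tilde E=E\rtimes\vartheta$. Since $\hat E$ is simply connected, twisted centralizers in $\hat E$ are connected. So all endoscopic groups of $\tilde E$ are split. One of the elliptic ones is $G$, with $\hat G=\hat E^\vartheta$. The others have only classical simple factors. The four distinguished orbits of $\hat G$ generate the orbits $E_6$, $D_5$, $E_6(a_3)$ and $D_4(a_1)$ of $\hat E$.

**Local transfer.** We write $f^{H'}$ for the transfer of $f$ to $H'$.

- **(T1)** At a finite place, $f\mapsto(f^{H'})$ identifies the space of cuspidal functions on $H$ with the sum, over elliptic $H'$, of the $\mathrm{Out}$-invariant stable cuspidal functions. For the elliptic inner products,
$$\langle f,g\rangle=\sum_{H'}\iota(H,H')\langle f^{H'},g^{H'}\rangle .$$
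Stable combinations of elliptic tempered characters of $H'$ separate its stable cuspidal functions. They transfer to combinations of elliptic tempered characters [A96].
- **(T2)** A stable cuspidal function on $G(F_\nu)$ is the transfer of a cuspidal function on $\tilde E(F_\nu)$ whose other transfers vanish [MW16, I.4].
- **(T3)** For split data, twisted or not, a spherical function transfers to the spherical function with the same transform on $\hat{\mathfrak t}$.

At finite places (T3) is the fundamental lemma [LMW]. At Archimedean places, transfer commutes with induction and preserves elliptic characters [MW16, IV]. A tempered spherical principal series is irreducible, and its ordinary or twisted character is induced from the torus. So spherical functions vanish on characters induced from elliptic characters of larger Levi subgroups, and (T3) follows.

**The trace formula.** Let $\mathcal S$ be a non-empty finite set of finite places. Let $c=(c_\nu)_{\nu\notin\mathcal S}$ be a family of spherical parameters, the Archimedean places included. We call $c$, or a representation with these parameters, *hyperbolic* if almost all Satake parameters have positive eigenvalues in the adjoint representation.

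For a function $f$ on $H(F_{\mathcal S})$, let $I^H_c(f)$ be the $c$-part of the discrete part of the trace formula:
$$I^H_c(f)=\sum_{\{M\}}\frac1{|W(M)|}\sum_{w}\frac{\operatorname{tr}\big(M_P(w)\,\mathcal I_{P,c}(f)\big)}{|\det(1-w\mid\mathfrak a_M)|}.\tag{2.2}$$
Here $M$ runs over the classes of Levi subgroups, and $\mathcal I_P$ is induced from the discrete spectrum of $M$. The element $w$ runs over the part of $W(M)$ where the determinant is non-zero. The operators $M_P(w)$ are unitary. The twisted distribution $\tilde I_c$ on $\tilde E$ has the same form, with $w$ in the corresponding twisted coset.

By [MW16, X.8.1] and (T3), there are stable distributions $S^{H'}_{c'}$ such that, for hyperbolic $c$,
$$I^H_c(f)=\sum_{H'}\iota(H,H')\sum_{c'\mapsto c}S^{H'}_{c'}(f^{H'}),\qquad 
\tilde I_c(\tilde f)=\sum_{H'}\tilde\iota(H')\sum_{c'\mapsto c}S^{H'}_{c'}(\tilde f^{H'}).\tag{2.3}$$
One has $\tilde\iota(G)=1$, as one also sees from the trivial representation.

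Only split $H'$ contribute to (2.3). Indeed, a Satake parameter of a non-split $H'$ acts on $\hat H'$ by an outer automorphism at infinitely many places. But an element with positive adjoint eigenvalues lies, modulo the center, in the identity component of every algebraic subgroup containing it.

For the constant family $c=(\lambda_e)$ we write $I_e^H$, $S_e^H$ and $\tilde I_e$. The dominant chamber of $\hat G$ lies in that of $\hat E$. Therefore the contribution of $G$ to $\tilde I_e$ is exactly $S_e^G$.

# 3. Local part

In this section we fix a finite place and omit it from the notation.

## 3.1 Negative distributions

For a strictly dominant $x\in X_*(T)$ put
$$\theta_x=\delta_B(x(\varpi))^{1/2}\operatorname{vol}(J)^{-1}\mathbf 1_{Jx(\varpi)J}.$$
Then $\operatorname{tr}\pi(\theta_x)=\sum_\mu q^{-\langle\mu,x\rangle}$, where the sum is over the unramified exponents of $\pi$. These functions are variants of Labesse's elementary functions [La]. We always take $x$ deep in the dominant cone.

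**Definition.** A distribution $\Theta$ is *negative* if $x\mapsto\Theta(\theta_x)$ is a finite combination of functions $q^{-\langle\mu,x\rangle}$ with $\operatorname{Re}\langle\mu,x\rangle\le0$ for all dominant $x$.

By Casselman's criterion, an irreducible Iwahori-spherical representation is negative if and only if it is cotempered. By the Geometric Lemma, parabolic induction preserves negativity.

**Lemma 3.1.**

1. The transfer of $\theta_x$ to a non-split endoscopic group is zero. Its transfer to a split one $H'$ is $\sum_w\theta_{w^{-1}x}$, where $w$ runs over the elements of $W$ that keep the positive roots of $\hat H'$ positive. In particular, transfer preserves negativity.
2. For a cocharacter $x$ of $G$, there is a function $\tilde\theta_x$ on $\tilde E$ whose transfers are given by the same formula. Its twisted trace on a representation $\Pi$ is a combination of the $q^{-\langle\mu,x\rangle}$, where $\mu$ runs over the $\vartheta$-fixed unramified exponents of $\Pi$.

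*Proof.* Every element of $Jx(\varpi)J$ is conjugate to an element of $x(\varpi)T(\mathcal O)$. The normalized orbital integral of $\theta_x$ is the characteristic function of the $W$-orbit of this coset. On the split torus, stable conjugacy is conjugacy and the transfer factor for normalized orbital integrals is $1$. A non-split group has no split maximal torus. This proves the formula. Negativity is preserved because $w^{-1}x$ is dominant for $H'$.

For part 2, the cocharacter lattice of the torus $T_E$ is a permutation module for $\vartheta$. So the norm identifies $T_E(F)/(1-\vartheta)T_E(F)$ with the split torus of $G(F)$. Lift $x$ to a strictly dominant cocharacter $y$. Let $\tilde\theta_x$ be the multiple of the characteristic function of $Jy(\varpi)\vartheta J$ whose normalized orbital integral is $1$ on $y(\varpi)T_E(\mathcal O)\vartheta$. The same argument computes its transfers. The last assertion is the twisted form of Casselman's character formula [Ro]. ∎

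## 3.2 Transfer of pseudo-coefficients

Let $H\in\mathcal F$ and let $e$ be distinguished. Let $f_{e,\rho}$ be a pseudo-coefficient of $\delta(e,\rho)$. These functions are orthonormal. Denote by $\sigma^H_e$ the stable orbital integral of $f_{e,1}$.

**Proposition 3.2.** For $s\in A_e$ one has
$$f_{e,\rho}^{H_s}=\operatorname{tr}\rho(s)\,\sigma_e^{H_s}.$$
The other elliptic transfers of $f_{e,\rho}$ vanish, and $\|\sigma_e^H\|^2=|A_e|^{-1}$.

*Proof.* We use induction on $\dim H$. Let $H'\ne H$ be elliptic, and let $\Theta'$ be a stable combination of its elliptic tempered characters. Let $\Theta$ be its transfer. Then $\Theta'(f_{e,\rho}^{H'})$ is the coefficient of $\delta(e,\rho)$ in $\Theta$. By (K2) and (K3), this coefficient is determined by the exponents of $\Theta$ in $W\lambda_e$.

- By Lemma 3.1 and (K1), there are no such exponents unless $H'=H_s$ for some $s\in A_e$.
- Let $H'=H_s$. By (U), these exponents come only from the discrete series $\delta(e,\rho')$ of $H_s$. By induction, the coefficient of $\delta(e,\rho')$ in $\Theta'$ is $\dim\rho'\cdot\Theta'(\sigma_e^{H_s})$. So the relevant exponents of $\Theta'$ are $\Theta'(\sigma_e^{H_s})$ times those of $H_*(Y_e^{H_s})$.
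- The fixed locus of $s$ in the flag variety is a union of flag varieties of $\hat H_s$, indexed by the elements $w$ of Lemma 3.1. On the $w$-th of them, the type $\mu$ becomes $w\mu$.

It follows that the multiplicity of $\mu\in W\lambda_e$ in $\Theta$ is
$$\Theta'(\sigma_e^{H_s})\,\chi\big(Y_e(\mu)^s\big)=\Theta'(\sigma_e^{H_s})\operatorname{tr}\big(s\mid H_*(Y_e(\mu))\big),$$
by the Lefschetz formula. By (K2), the required coefficient is $\operatorname{tr}\rho(s)\,\Theta'(\sigma_e^{H_s})$. This proves the assertions for $H'\neq H$.

Now (T1), (2.1) and the induction hypothesis give
$$\langle f^H_{e,\rho},f^H_{e,\rho'}\rangle=\delta_{\rho\rho'}-\sum_{[s]\ne1}\frac{\operatorname{tr}\rho(s)\operatorname{tr}\rho'(s)}{|Z_{A_e}(s)|}=\frac{\dim\rho\,\dim\rho'}{|A_e|}.$$
Hence $\|\sigma_e^H\|^2=|A_e|^{-1}$, and $f^H_{e,\rho}-\dim\rho\cdot\sigma_e^H$ has norm zero. ∎

# 4. The discrete spectrum of the auxiliary groups

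## 4.1 Groups of classical type

**Lemma 4.1.** Let $H$ be reductive with classical simple factors, and let $\pi$ be a hyperbolic discrete automorphic representation. Then all finite components of $\pi$ are cotempered. Moreover, there is a distinguished $e\in\hat{\mathfrak h}$ such that, modulo the center, almost all Satake parameters and all Archimedean infinitesimal characters of $\pi$ are given by $\lambda_e$.

*Proof.* The assertions are unchanged by unitary twists and by pull-back to the simply connected cover of the derived group. Discrete representations restrict to discrete representations of that cover. They also extend from $SL_n$ to $GL_n$ and from $\mathrm{Spin}_N$ to $\mathrm{GSpin}_N$ ([HS, Chapter 4], [Xu, §5]). So we may take $H$ to be $GL_n$, $Sp_{2n}$ or $\mathrm{GSpin}_N$.

Let $\tau$ be a unitary hyperbolic cuspidal representation of $GL_n$. The eigenvalues of $c_\nu(\tau)$ have a common argument, so $|\operatorname{tr}c_\nu(\tau)^k|\ge n$ for all $k$. Thus the partial $L$-function $L(s,\tau\times\tilde\tau)$ has a pole of order at least $n^2$ at $s=1$, which forces $n=1$. It follows that the cuspidal support of a hyperbolic representation of $GL_n$ consists of characters $\chi|\cdot|^{a_i}$, with a single $\chi$ and real $a_i$. This settles $GL_n$.

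For $\mathrm{GSpin}_N$, apply the last statement to the weak lift to a general linear group, which exists by [CFK] applied to the cuspidal support. After a twist, the Satake parameters of $\pi$ have positive eigenvalues and the connected center acts trivially. So $\pi$ descends to $SO_N$.

For $SO_N$ and $Sp_{2n}$, the Arthur parameter of $\pi$ is now a sum of distinct irreducible representations of $SL_2(\mathbb C)$. It is therefore given by a distinguished $e$. The local packets have the stated infinitesimal characters. At finite places they consist of Aubert duals of tempered representations [A13, AGIKMS]. ∎

**Corollary 4.2.**

1. Let $H$ be semisimple with classical factors and let $c$ be hyperbolic. Then $S_c^H$ is negative at each place of $\mathcal S$, for every choice of test function at the other places.
2. Let $H\in\mathcal F$ and let $e$ be distinguished. Then $I_e^H$ is the trace on the corresponding part of the discrete spectrum, and
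$$I_e^H(f)=\sum_{[s]\subset A_e}\iota(H,H_s)\,S_e^{H_s}(f^{H_s}).\tag{4.1}$$

*Proof.* By Lemma 4.1, every term of (2.2) is negative. Part 1 follows by induction from (2.3) and Lemma 3.1.

For part 2, consider a Levi subgroup $M\neq H$ of $H$ or of an iterated endoscopic group of $H$. Let $\pi'$ be a discrete representation of $M$ whose parameters outside $\mathcal S$ map to $\lambda_e$. The nilpotent element given by Lemma 4.1 lies in the orbit of $e$. As $e$ is distinguished, $M$ is semisimple. So only $M=H$ contributes to (2.2) for $H$.

By Lemma 4.1, (K1) and (U), the parameter of $\pi'$ is $\lambda_e$ at every place outside $\mathcal S$. Hence only the constant family contributes to (2.3), and only on the groups $H_s$. ∎

## 4.2 Absence of cusp forms

**Lemma 4.3.** There is no cuspidal automorphic representation in any of the following situations.

1. It is hyperbolic, and the group has a simple factor of type $A_n$, $B_2$, $B_3$, $C_3$, $D_4$ or $D_5$.
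2. It is nearly equivalent to $\pi_e^G$, where $e$ is of type $F_4$, $F_4(a_1)$ or $F_4(a_2)$.
3. It is nearly equivalent to $\pi_e^E$, where $e$ is distinguished in $\hat G$.

*Proof.* We begin with $e$ of type $D_4(a_1)$ in $\hat E$. The $27$-dimensional representation restricts to the corresponding $SL_2$ as three copies of the sum of the representations of dimensions $5$, $3$ and $1$. With partial $L$-functions,
$$L(s,\pi)=\zeta(s-2)^3\,\zeta(s-1)^6\,\zeta(s)^9\,\zeta(s+1)^6\,\zeta(s+2)^3 .$$
Suppose that $\pi$ is cuspidal, and pull it back to the Levi subgroup of type $E_6$ in adjoint $E_7$. The global intertwining operator is $L(s,\pi)/L(s+1,\pi)$ times finitely many unnormalized local operators. These local operators have no zeros. So the global operator has a pole of order at least three at $s=3$. This is impossible, since for cuspidal data on a maximal Levi subgroup the poles in $\operatorname{Re}s>0$ are simple [MW95, IV.3.11].

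In the other cases we use Fourier coefficients. In case 1, we first restrict to the simple factor and apply Lemma 4.1. Thus almost all components are of the form $\pi_\nu(e,1)$. Their wavefront set is the closure of the Barbasch–Vogan dual of $e$ [CMO]. By [MW87], every orbit supporting a Fourier coefficient lies in this closure.

A cusp form has a Fourier coefficient attached to a rational nilpotent element $X$ that lies in no proper Levi subalgebra over $F$ [GGS, §8]. It is therefore enough to find a non-trivial split torus centralizing $X$, for each non-zero orbit in these closures. We use the Jacobson–Morozov grading of $X$.

- In the minimal orbit, $X$ is conjugate to a root vector.
- For $(3,1^4)$ in $B_3$, $\tilde A_1$ in $F_4$ and $2A_1$ in $E_6$, the element $X$ is an anisotropic vector in a split quadratic space of dimension $5$, $7$ and $8$ respectively. The group $\mathrm{Spin}(X^\perp)$ is isotropic.
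- For $A_1+\tilde A_1$ in $F_4$ and $3A_1$ in $E_6$, an $SL_2$ factor of the Levi subgroup acts trivially on the degree two part.
- For $A_2$ in $E_6$, the element $X$ is generic in $\wedge^3F^6$. Its stabilizer contains $SL_3$ over a quadratic étale algebra. ∎

## 4.3 The residual spectrum of $E_6$

Let $H$ be the adjoint group of a Levi subgroup of $E$, possibly $E$ itself. The proper Levi subgroups $L$ of $\hat H$ have factors of types $A_n$, $D_4$ and $D_5$. Consequently:

- **(A)** For a distinguished nilpotent element of such an $L$, the centralizer of its triple in $L$ is $Z(L)$.

Let $\lambda\in\hat{\mathfrak t}$ take integer values on the roots. Let $\mathcal A^2$ be the space of square-integrable automorphic forms with cuspidal support $|\cdot|^\lambda$ that are fixed by $J_\nu$ for $\nu\in\mathcal S$ and by $K_\nu$ for $\nu\notin\mathcal S$.

**Proposition 4.4.** One has $\mathcal A^2=0$ unless $\lambda\in W\lambda_e$ for a distinguished $e$. In that case $\mathcal A^2$, as a module over the Iwahori–Hecke algebras at $\mathcal S$, is a subquotient of
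$$\Big(\bigotimes_{\nu\in\mathcal S}\ \bigoplus_\rho\rho\otimes\pi_\nu(e,\rho)^{J_\nu}\Big)^{A_e}.$$

*Proof.* By unitarity we may assume that $-\lambda\in W\lambda$. Put $n=|\mathcal S|$. Call $\mu\in W\lambda$ *good* if $\langle\mu,x\rangle>0$ for all dominant $x\ne0$, and *bad* otherwise.

**Pseudo-Eisenstein series.** Let $\mathcal O_\mu$ be the completed local ring of $\hat{\mathfrak t}$ at $\mu$, and let $\mathcal K$ be the fraction field of $\mathcal O_\lambda$. Let $\mathcal I_\mu$ be the $\mathcal O_\mu$-module of formal sections of the global principal series at the given level. Put $\mathcal I=\oplus_{\mu\in W\lambda}\mathcal I_\mu$.

Projecting pseudo-Eisenstein series orthogonally to $\mathcal A^2$ gives a surjective Hecke-equivariant map. It depends only on finite jets of the section along $W\lambda$. So it defines a surjection $\mathrm{pr}:\mathcal I\to\mathcal A^2$. By Langlands' criterion, $\mathrm{pr}$ kills $\mathcal I_\mu$ for bad $\mu$.

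For $u$ in the formal neighborhood of $\lambda$, set
$$\mathcal P\phi(u)=\sum_{w\in W}M(w,u)^{-1}\phi(wu).$$
The pseudo-Eisenstein series of $\phi$ pairs with the Eisenstein series of $\phi'$ at $-\bar u$ to give $\langle\mathcal P\phi(u),\phi'\rangle$. Every element of $\mathcal A^2$ is a combination of Taylor coefficients of Eisenstein series with their poles cleared [Fr]. Hence $\mathrm{pr}$ kills $\ker\mathcal P$. Thus $\mathcal A^2$ is a quotient of
$$\mathcal P\mathcal I\Big/\sum_{\mu\text{ bad}}\mathcal P\mathcal I_\mu.\tag{4.2}$$

**A formula for $\mathcal P$.** For $\nu\in\mathcal S$, let $\mathcal V_\nu$ be the $\mathcal K$-space of $J_\nu$-fixed vectors in $i_T^H(u)$. We identify it with the corresponding space for $wu$ by the intertwining operator that preserves the spherical vector.

The $J_\nu$-fixed section $\xi_\nu$ supported on the big cell generates all $J_\nu$-fixed sections under the Hecke algebra. It is an eigenvector of the Bernstein subalgebra. Let $\xi_{\nu,w}\in\mathcal V_\nu$ be its value at $wu$. By [Ca], the spherical vector is $\sum_wv_{\nu,w}$, where
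$$v_{\nu,w}=c_\nu(wu)\,\xi_{\nu,w},\qquad c_\nu=\prod_{\alpha>0}c_{\nu,\alpha},\qquad c_{\nu,\alpha}=\frac{1-q_\nu^{-1-\alpha}}{1-q_\nu^{-\alpha}} .$$

Let $\zeta^*$ be the completed zeta function and put $r=\prod_{\alpha>0}\zeta^*(1+\alpha)^{-1}$. By the Gindikin–Karpelevich formula and the functional equation, $M(w,u)$ becomes the scalar $r(u)/r(wu)$. So for $a\in\mathcal O_\mu$,
$$r\cdot\mathcal P(a\otimes_\nu\xi_\nu)=\sum_{w\lambda=\mu}\Big(a\,r\prod_\nu c_\nu^{-1}\Big)(wu)\ \otimes_\nu v_{\nu,w}.\tag{4.3}$$

**Geometric interpretation.** We grade subalgebras of $\hat{\mathfrak h}$ by the eigenvalues of $\lambda$, and we use the subscript $0$ for centralizers of $\lambda$. Put $H_0=Z_{\hat H}(\lambda)$ and $V=\hat{\mathfrak h}_1$. Let
$$\tilde V=\{(X,\mathfrak b):X\in V,\ \ \lambda,X\in\mathfrak b\}=\bigsqcup_\mu\tilde V(\mu),$$
decomposed by type. Let $Z$ be the $n$-fold fiber power of $\tilde V$ over $V$, and let $\Delta:\tilde V\to Z$ be the diagonal. We use completed equivariant Borel–Moore homology and put $\mathcal C=H_*^{H_0}(Z)$.

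Each completed Iwahori–Hecke algebra is isomorphic to the convolution algebra $\mathcal R=H_*^{H_0}(\tilde V\times_V\tilde V)$ [L89, L95]. We take the isomorphism that differs from the one in (K2) by the Iwahori–Matsumoto involution. Then $H_*^{H_0}(\tilde V)=\oplus_\mu\mathcal O_\mu$ is the module generated by the spherical vector, via $a\mapsto\sum_wa(wu)v_{\nu,w}$. Indeed, on this module the Hecke algebra is generated by multiplications and by the operators $a\mapsto(1+s_\alpha)(c_{\nu,\alpha}a)$. Up to units, their components are the standard generators of $\mathcal R$.

Localization at the torus fixed points gives an $\mathcal R^{\otimes n}$-linear map $\mathcal C\to\otimes_\nu\mathcal V_\nu$. Fix $\mu$ and put
$$p_k=\prod_{\alpha>0,\ \alpha(\mu)=k}(\alpha-k).$$
The Euler class of $\tilde V$ at the fixed point indexed by $w$ is $\pm(p_0p_1)(wu)$. Hence $\Delta_*(a[\tilde V(\mu)])$ is sent to
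$$\pm\sum_{w\lambda=\mu}\big(a\,(p_0p_1)^{n-1}\big)(wu)\ \otimes_\nu v_{\nu,w}.\tag{4.4}$$

Since $\lambda$ is integral, $r=p_0p_{-1}$ and $c_\nu=p_{-1}/p_0$ up to units of $\mathcal O_\mu$. So, up to such units, (4.3) and (4.4) differ by the factor
$$\big(p_0^2\,(p_1p_{-1})^{1-n}\big)(wu).$$
Apart from a sign depending only on $\mu$, this factor is independent of $w$ and $\mu$. Indeed, $p_0^2$ and $p_1p_{-1}$ give the products over all roots with value $0$ and $1$ on $\lambda$, respectively.

Let $\mathcal C_{bad}$ be the submodule generated by the $\Delta_*H_*^{H_0}(\tilde V(\mu))$ with $\mu$ bad. We have shown that (4.2) is a subquotient of $\mathcal C/\mathcal C_{bad}$.

**The contribution of an orbit.** There are finitely many $H_0$-orbits in $V$. Let $O=H_0X$ be one of them, and let $Y$ be the fiber of $\tilde V$ over $X$. Choose a triple for $X$ with $h\in\hat{\mathfrak h}_0$. Then $z=\lambda-h/2$ is central in the Lie algebra of the centralizer of the triple in $H_0$. Let $C$ be a maximal torus of this centralizer.

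If $C=1$, then $\lambda=h/2$, the element $X$ is distinguished, and $O$ is open. Suppose that $C\neq1$. We claim that every class over $O$ is the restriction of a class supported over $\overline O$ that lies in $\mathcal C_{bad}$.

Put $L=Z_{\hat H}(C)$. It is a proper Levi subgroup in which $X$ is distinguished. Choose a parabolic subgroup $P=LN$ with $z\le0$ on $\mathfrak n$.

- The type of a Borel subalgebra of $\mathfrak p$ containing $\lambda$ is bad, because $\operatorname{tr}(\lambda\mid\mathfrak n)=\operatorname{tr}(z\mid\mathfrak n)\le0$.
- The eigenvalues of $h$ on $\mathfrak p_1$ are positive. So $\operatorname{ad}X$ maps $\mathfrak p_0$ onto $\mathfrak p_1$, and $\mathfrak n_0$ onto $\mathfrak n_1$. Hence $P_0X$ is dense in $\mathfrak p_1$, and $H_0\times_{P_0}\mathfrak p_1$ maps onto $\overline O$.
- The element $z$ is negative on the unipotent radical of the stabilizer $H_{0,X}$. So $P_{0,X}$ contains a Borel subgroup of $H_{0,X}^0$. The dense orbit $H_{0,X}/P_{0,X}$ in the fiber of $H_0\times_{P_0}\mathfrak p_1$ over $X$ is therefore complete, and it is the whole fiber.

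Consider the components of $\tilde V$ whose types come from $\mathfrak p$. They lie over $\overline O$. Over $O$ their union is $H_0\times_{P_{0,X}}Y_L$, where $Y_L\subset Y$ consists of the Borel subalgebras contained in $\mathfrak p$.

By (A), the reductive part of $P_{0,X}$ is $Z(L)=Z(\hat H)C$. Push-forward along $H_{0,X}/P_{0,X}$, a finite union of flag varieties, gives an $\mathcal R^{\otimes n}$-linear surjection
$$H_*^C(Y^n)=H_*^{P_{0,X}}(Y^n)\longrightarrow H_*^{H_{0,X}}(Y^n)=H_*^{H_0}(Z|_O).$$
It remains to show that $\Delta_*[Y_L]$ generates $H_*^C(Y^n)$ over $\mathcal R^{\otimes n}$ and $H_C^*$. As $Y$ has no odd homology, Nakayama's lemma reduces this to the same statement for $H_*(Y)^{\otimes n}$.

By (A), $H_*(Y_L)$ is an irreducible module for the Hecke algebra of $L$ [L02, Theorem 1.22]. So the non-zero vector $\Delta_*[Y_L]$ generates $H_*(Y_L)^{\otimes n}$. Since $[X,\mathfrak n_0]=\mathfrak n_1$, the induction theorem [L02, Corollary 1.18] shows that $H_*(Y)$ is induced from $H_*(Y_L)$, and hence generated by it. This proves the claim.

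**Conclusion.** By induction on the orbits, $\mathcal C_{bad}$ contains all classes supported over the orbits with $C\ne1$. So $\mathcal C=\mathcal C_{bad}$ unless $\lambda=\lambda_e$ with $e$ distinguished. In that case $\mathcal C/\mathcal C_{bad}$ is a subquotient of the homology over the open orbit, which is $(H_*(Y_e)^{\otimes n})^{A_e}$. ∎

**Corollary 4.5.** Let $e$ be distinguished in $\hat G$, and let $\pi_M$ be a discrete representation of a Levi subgroup $M\subseteq E$ that contributes to $\tilde I_e$.

1. For $\nu\in\mathcal S$, the representation $i_M^E(\pi_{M,\nu})$ is negative, and its exponents are conjugate to $\lambda_e$.
2. If $e$ is of type $F_4(a_3)$, then $M$ is of type $D_4$. Moreover, $\pi_M$ is the spherical representation attached to $(5,3)$, and it has multiplicity one.

*Proof.* By Lemma 4.3, the cuspidal support of $\pi_M$ lies on the torus. It is a character with positive values at almost all places, so it equals $|\cdot|^\lambda$ with $\lambda$ conjugate to $\lambda_e$. This $\lambda$ is integral. The central character of $\pi_M$ is unitary and positive, and hence trivial.

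Proposition 4.4 now gives part 1. It also shows that the orbit of $e$ contains a distinguished element of $\hat{\mathfrak m}$. For $D_4(a_1)$ this determines $M$ and the element, by the Bala–Carter classification. The group $A_e^M$ is trivial, which gives part 2. ∎

# 5. Global results

### Sketch of the proof

- Section 5.1 shows that pseudo-coefficients compute actual multiplicities.
- Section 5.2 reduces the formula to the multiplicity of the spherical member.
- Section 5.3 determines this multiplicity for $F_4(a_3)$.
- Section 5.4 constructs the supercuspidal member.
- Sections 5.5 and 5.6 complete the proofs.

## 5.1 The local components

**Proposition 5.1.** Let $\pi$ be a discrete representation contributing to $I_e^G$. Assume that each $\pi_\nu$ with $\nu\in\mathcal S$ is Iwahori-spherical or supercuspidal. Then its Iwahori-spherical components are cotempered.

*Proof.* At the Iwahori-spherical places take $f_\nu=\theta_{x_\nu}$ and $\tilde f_\nu=\tilde\theta_{x_\nu}$. At the other places let $f_\nu$ be a normalized matrix coefficient, and lift its stable orbital integral by (T2). Then $\tilde f^G=f^G$, and (2.3) gives
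$$S_e^G(f^G)=\tilde I_e(\tilde f)-\sum_{H'\ne G}\tilde\iota(H')\sum_{c'}S^{H'}_{c'}(\tilde f^{H'}).$$
The right side is negative in each variable $x_\nu$, by Lemma 3.1 and Corollaries 4.2 and 4.5. By (4.1), so is $I_e^G(f)$.

On the other hand, $I_e^G(f)$ is a combination of the functions $\prod_\nu q_\nu^{-\langle\mu_\nu,x_\nu\rangle}$ with non-negative coefficients. Every tuple of exponents of $\pi$ occurs in it. Hence these components of $\pi$ are negative. ∎

A representation on which $f_{e,\rho}$ has non-zero trace is a subquotient of $i_T^H(\lambda_e)$. If it is cotempered, it is some $\pi(e,\rho')$. The rank is even, so $\pi(e,\rho')$ and $\delta(e,\rho')$ differ by a combination of properly induced representations. The trace is therefore $\delta_{\rho\rho'}$. Thus Proposition 5.1 and Lemma 4.1 give, for every $H\in\mathcal F$,
$$m_{disc}(\pi(\eta))=I_e^H\big(\otimes_{\nu\in\mathcal S}f_{e,\rho_\nu}\big),\tag{5.1}$$
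where $\mathcal S$ contains the places at which $\rho_\nu\neq1$.

## 5.2 Reduction to the spherical member

**Lemma 5.2.** Let $H\in\mathcal F$ and let $e$ be distinguished, with $(H,e)\ne(G,F_4(a_3))$. Then $m_{disc}(\pi_e^H)=1$.

*Proof.* By [DHO, KO], $\pi_e^H$ occurs exactly once with cuspidal support on the torus. If $e$ is regular, $\pi_e^H$ is the trivial representation and the claim is clear. If $e$ is not regular, Lemma 4.3 excludes all other cuspidal supports, except when $H=PGSp_8$ and $e=(5,3,1)$.

In this case no local component is isomorphic to a non-trivial twist of itself. So the pull-back of $\pi_e^H$ to $Sp_8(\mathbb A)$ is irreducible. An automorphic realization is determined by evaluation at the identity. Hence pull-back of functions embeds the multiplicity space in that of $\pi_e^{Sp_8}$. The latter is one-dimensional by [A13, Theorem 1.5.2], since the local packets are multiplicity free [AGIKMS, M17]. ∎

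**Proposition 5.3.** For every $H\in\mathcal F$, every distinguished $e$ and every non-empty $\mathcal S$,
$$S_e^H\big(\otimes_{\nu\in\mathcal S}\sigma^H_{e,\nu}\big)=m_{disc}(\pi_e^H)-1+|A_e|^{-1}.\tag{5.2}$$

*Proof.* We use induction on $\dim H$. By Lemma 5.2, the left side for $H_s$ with $s\ne1$ equals $|A_e^{H_s}|^{-1}$. Apply (4.1) to $\otimes f_{e,1}$. By (5.1), Proposition 3.2 and (2.1),
$$m_{disc}(\pi_e^H)=S_e^H\big(\otimes\sigma^H_{e,\nu}\big)+\sum_{[s]\ne1}|Z_{A_e}(s)|^{-1}.$$
The last sum is $1-|A_e|^{-1}$. ∎

## 5.3 The stable term for $F_4(a_3)$

**Proposition 5.4.** If $e$ is of type $F_4(a_3)$, then $m_{disc}(\pi_e^G)=1$.

*Proof.* Put $\kappa=m_{disc}(\pi_e^G)-\frac{23}{24}$. Lift $\sigma^G_{e,\nu}$ to $\tilde\sigma_\nu$ by (T2). By (2.3) and (5.2),
$$\kappa=\tilde I_e\big(\otimes_{\nu\in\mathcal S}\tilde\sigma_\nu\big)\quad\text{for every non-empty }\mathcal S .$$

By Corollary 4.5, only one Levi subgroup $M$ and one irreducible spherical representation $\pi_M$ contribute. The group $W(M)\cong S_3$ acts on the plane $\mathfrak a_M$ by its reflection representation. The twisted coset is $-W(M)$. Its elements with $\det(1-w)\ne0$ are $-1$ and the two rotations of order six. The determinants are $4$, $1$ and $1$.

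Each of the three unitary operators in (2.2) is a scalar of absolute value one times a tensor product of local operators fixing the spherical vectors. So there are numbers $a_w$ and $b_{w,\nu}$, independent of $\mathcal S$, such that
$$\kappa=\sum_wa_w\prod_{\nu\in\mathcal S}b_{w,\nu},\qquad\sum_w|a_w|\le\frac16\Big(\frac14+1+1\Big)=\frac38 .\tag{5.3}$$

We now eliminate the $b_{w,\nu}$. Let $\Omega$ be the set of $w$ for which $b_{w,\nu}\ne1$ at infinitely many places. Choose distinct places $\nu_0$ and $\nu_w$, for $w\in\Omega$, with $b_{w,\nu_w}\ne1$. Choose them so that $b_{w',\nu}=1$ at all of them whenever $w'\notin\Omega$.

For $\Omega'\subseteq\Omega$, take (5.3) with $\mathcal S=\{\nu_0\}\cup\{\nu_w:w\in\Omega'\}$, and multiply it by $\prod_{w\in\Omega\setminus\Omega'}(-b_{w,\nu_w})$. Summing over $\Omega'$ gives
$$\kappa\prod_{w\in\Omega}(1-b_{w,\nu_w})=\sum_{w'\notin\Omega}a_{w'}\prod_{w\in\Omega}(1-b_{w,\nu_w}).$$
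Hence $|\kappa|\le\frac38$. The only integer within $\frac38$ of $\frac{23}{24}$ is $1$. ∎

## 5.4 The supercuspidal member

Let $e$ be of type $F_4(a_3)$ and let $\nu$ be finite. By (T1), there is a cuspidal function $f_{e,\mathrm{sgn}}$ with transfers $\mathrm{sgn}(s)\sigma_e^{G_s}$ and no other non-zero transfers. By Proposition 3.2 and (2.1), the five functions $f_{e,\rho}$ are orthonormal.

**Proposition 5.5.** The function $f_{e,\mathrm{sgn}}$ is a pseudo-coefficient of an irreducible supercuspidal representation $\pi_\nu(e,\mathrm{sgn})$. This representation satisfies Theorem 1.1(1).

*Proof.* Let $t\in S_4$ have order three. Then $G_t$ is of type $A_2\times A_2$, the element $e$ is regular in its dual, and $\iota(G,G_t)=\frac13$. Let $\chi$ be the character of $[2,2]$. The class function
$$1-\chi+\mathrm{sgn}=\chi^2-2\chi$$
equals $3$ on the class of $t$ and vanishes elsewhere. So, for every cuspidal $f$,
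$$\langle f,\ f_{e,1}-f_{e,[2,2]}+f_{e,\mathrm{sgn}}\rangle=\langle f^{G_t},\sigma_e^{G_t}\rangle=\operatorname{tr}\mathrm{St}(f^{G_t})=\operatorname{tr}\mathbf 1(f^{G_t}).\tag{5.4}$$

- *Integrality.* Let $\delta$ be a discrete series other than the four $\delta_\nu(e,\rho)$, with pseudo-coefficient $f_\delta$. Using two further places, put
$$N(\rho,\rho')=I_e^G(f_\delta\otimes f_{e,\rho}\otimes f_{e,\rho'}),\qquad\rho,\rho'\in\{1,[2,2]\}.$$
These numbers are integers, since pseudo-coefficients have integer traces on irreducible representations. In $N([2,2],[2,2])-2N([2,2],1)$, only the term $s=t$ of (4.1) survives. The distribution $S_e^{G_t}$ is the character of the trivial representation. By (5.4), this difference equals $\langle f_\delta,f_{e,\mathrm{sgn}}\rangle$, which is therefore an integer.

- *Irreducibility.* Evaluation at the identity is stable. So $f_{e,\mathrm{sgn}}(1)=f_{e,1}(1)$, and this is a formal degree, hence positive. By the Plancherel formula, $\langle f_\delta,f_{e,\mathrm{sgn}}\rangle\ge1$ for some discrete series $\delta$. Both functions have norm one, so $f_{e,\mathrm{sgn}}=f_\delta$. By (5.4) and (T1), the transfer of $\mathrm{St}$ is $\delta_\nu(e,1)-\delta_\nu(e,[2,2])+\delta$.

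- *Supercuspidality.* Let $M$ be a proper Levi subgroup of $G$. By [Hi], the Jacquet module of this transfer along $M$ is a sum of transfers of Jacquet modules of $\mathrm{St}$. The endoscopic groups of $M$ that occur are dual to centralizers in $\hat M$ of elements of order three. Since $\hat M$ is of classical type, these centralizers are Levi subgroups, and the transfers are parabolic inductions. So all constituents have cuspidal support in $W\lambda_e$. By (K2), $\delta$ is not a subquotient of $i_T^G(\lambda_e)$. Hence its proper Jacquet modules vanish. ∎

## 5.5 The proof of Theorem 1.1

Part 1 is Proposition 5.5. Since Proposition 5.1 allows supercuspidal components, (5.1) now holds for every $\eta$.

By Lemma 5.2 and Propositions 5.3 and 5.4, one has $S_e^{G_s}(\otimes\sigma_{e,\nu}^{G_s})=|A_e^{G_s}|^{-1}$ for all $s$. Substituting this in (4.1), and using Proposition 3.2 and (2.1), we obtain
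$$m_{disc}(\pi(\eta))=\sum_{[s]\subset A_e}\frac1{|Z_{A_e}(s)|}\prod_\nu\operatorname{tr}\rho_\nu(s)=m(\eta).$$
This is part 2.

For part 3, let $\mathcal S$ contain the places where $\pi_\nu\ne\pi_\nu(e,1)$. At one further place $\nu_0$ put
$$g=|A_e|^{-1}\sum_\rho\dim\rho\cdot f_{e,\rho}.$$
Then $g^G=\sigma^G_e$, and the other transfers of $g$ vanish. Lift $\sigma_e^G$ to $\tilde\sigma$ by (T2). Then
$$I_e^G\big(\otimes_{\nu\in\mathcal S}\theta_{x_\nu}\otimes g\big)=\tilde I_e\big(\otimes_{\nu\in\mathcal S}\tilde\theta_{x_\nu}\otimes\tilde\sigma\big).$$

By Proposition 5.1, $g$ has non-negative trace on every representation contributing to the left side. Its trace on $\pi_{\nu_0}$ is positive. So every tuple of exponents of $\pi$ occurs on the left. By Corollary 4.5, only exponents in $W\lambda_e$ occur on the right. Thus each $\pi_\nu$ is a cotempered subquotient of $i_T^G(\lambda_e)$. By (K2), it is some $\pi_\nu(e,\rho)$. ∎

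## 5.6 The proof of Corollary 1.2

By [Ha], $\pi^{\mathcal S,3}$ is discrete when $|\mathcal S|=2$. So Theorem 1.1(3) places $\pi^3_{2,\nu}$ in the packet. Its space of Iwahori-fixed vectors has dimension $19$ [Ha]. The dimensions for $\rho=[4],[3,1],[2,2],[2,1,1]$ are $42$, $19$, $10$ and $1$ [Re]. Hence $\pi^3_{2,\nu}=\pi_\nu(e,[3,1])$.

The character of $[3,1]$ takes the values $3,1,-1,0,-1$ on classes of sizes $1,6,3,8,6$. This gives the formula for $m_{disc}$.

By Lemma 4.3, a residual realization has cuspidal support on the torus. It is therefore determined by its constant term along $B$. Fix spherical vectors outside $\mathcal S$. The part of the constant term with exponent $\mu$, evaluated at the identity, is a functional on $\otimes_{\nu\in\mathcal S}R_{\nu,\mu}$. Here $R_{\nu,\mu}$ is the generalized $\mu$-eigenspace in the Jacquet module of $\pi^3_{2,\nu}$.

The groups $T(F_\nu)$ all act on the constant term by translations of the same real vector space. So this functional factors through the tensor product of the $R_{\nu,\mu}$ over $\mathcal O_\mu$.

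By the computation of the Jacquet module in [Ha], $\dim R_{\nu,\mu}\le2$ except for $\mu=[0,-1,0,1]$, where the dimension is $4$. In that case $R_{\nu,\mu}$ is the irreducible module of the nil-Hecke algebra of type $A_1\times A_1$, which is cyclic over $\mathcal O_\mu$. Thus each $R_{\nu,\mu}$ has at most two generators, and
$$m_{res}(\pi^{\mathcal S,3})\le\sum_\mu2^{n-1}\dim R_{\nu,\mu}=19\cdot2^{n-1}.\qquad∎$$
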